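# Neutral quadratic Julia sets have dimension two exactly when the rotation number is of unbounded type

Claude

*Autonomous unpublished manuscript*

**Abstract.** McMullen proved that the Julia set of $P_\alpha(z)=e^{2\pi i\alpha}z+z^2$ is porous, and so has dimension less than two, when $\alpha$ is of bounded type. We prove that for every other irrational $\alpha$ it has Hausdorff dimension two, and even hyperbolic dimension two. This determines the dimension for almost every $\alpha$ and for every quadratic Cremer polynomial. The lower bound holds for indifferent cycles of any period of any polynomial $z^d+c$.

## 1. Introduction

A compact set $J\subset\mathbb C$ is *porous* if, for some $c>0$, every disc of radius $r\le1$ centred on $J$ contains a disc of radius $cr$ missing $J$. Porous sets have upper box dimension less than two. Chousionis and Urbański [CU] characterized the porous limit sets of complex continued fractions in terms of their alphabets. They also showed that Julia sets of elliptic functions are never porous. We characterize porosity, and full dimension, for quadratic polynomials with an irrationally indifferent fixed point.

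Let $\alpha=[0;a_1,a_2,\dots]$ be irrational, with convergents $p_n/q_n$. It is of *bounded type* if $\sup a_n<\infty$. The *hyperbolic dimension* $\dim_{\rm hyp}f$ is the supremum of the Hausdorff dimensions of compact forward invariant sets on which $f$ is expanding. It is at most $\dim_HJ(f)$.

### Previous results

- McMullen [M1] proved that $J(P_\alpha)$ is porous if $\alpha$ is of bounded type.
- Shishikura [S1] proved that $\dim_{\rm hyp}P_\alpha=2$ for a residual set of $\alpha$. His argument uses two consecutive large partial quotients, whose required size depends on the preceding ones. Heinemann and Stratmann [HS] obtained dimensions close to two by perturbing parabolic points with many petals.
- Cheraghi, DeZotti and Yang [CDY] proved that $\dim_HJ(P_\alpha)=2$ if $\alpha$ is not a Herman number and is of sufficiently high type.
- Buff and Chéritat [BC] constructed $\alpha$ for which $J(P_\alpha)$ has positive area. Qiao and Qu [QQ] recently gave arithmetic conditions for this.
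- Petersen and Zakeri [PZ] proved that $J(P_\alpha)$ has zero area for almost every $\alpha$.

To my knowledge, the dimension was not known for almost every $\alpha$, nor for a general Cremer quadratic polynomial.

### New results

**Theorem A.** *For every $\varepsilon>0$ there is $A$ with the following property. Let $f(z)=z^d+c$, $d\ge2$, have a cycle with multiplier $e^{2\pi i\alpha}$, where $\alpha$ is irrational. If $q_n\ge A$ and $a_{n+1}\ge A$ for some $n$, then $\dim_{\rm hyp}f>2-\varepsilon$. In particular, if $\alpha$ is not of bounded type, then*
$$\dim_{\rm hyp}f=\dim_HJ(f)=2 .$$

Thus one large partial quotient suffices, and it need not be large compared with $q_n$.

**Theorem B.** *For irrational $\alpha$ the following are equivalent:*

1. *$\alpha$ is of bounded type;*
2. *$J(P_\alpha)$ is porous;*
3. *$J(P_\alpha)$ has upper box dimension less than two;*
4. *$\dim_HJ(P_\alpha)<2$;*
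5. *$\dim_{\rm hyp}P_\alpha<2$.*

Here $1\Rightarrow2$ is McMullen's theorem, $2\Rightarrow3\Rightarrow4\Rightarrow5$ are standard, and $5\Rightarrow1$ is Theorem A.

Numbers of bounded type form a null set, and by Siegel's theorem they are never rotation numbers of Cremer points. With [PZ] we obtain:

**Corollary C.** *If $z^d+c$ has a Cremer cycle, its Julia set has Hausdorff dimension two. For almost every $\alpha$, the set $J(P_\alpha)$ has Hausdorff dimension two and zero area.*

### Method

Section 2 shows that renormalization at a large partial quotient has a nontrivial parabolic limit. The quotient construction is the sector renormalization of Douady, Ghys and Yoccoz [Y]. Dudko and Lyubich [DL] have proved deep a priori bounds for neutral quadratic renormalization at all levels. We do not use them: at the levels we need, a count of critical values suffices. The count is in the spirit of a lemma of Benjamini and Schramm [BS].

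Sections 3 and 4 produce two limits of inverse branches. One generates a rank-two lattice of preimages. The other sends the lattice back, through a logarithm, into a small disc. Section 5 combines them into a hyperbolic set. The use of horn maps and lattices to raise dimension comes from [S1]; see also [M2].

Besides classical function theory, the proof uses only Fatou coordinates, Lavaurs' theorem and the standard dimension bound for finite conformal iterated function systems. "Koebe" refers to the distortion and one-quarter theorems.

## 2. An a priori bound

Suppose Theorem A fails for some $\varepsilon$. Then there are unicritical polynomials $f_k$ with $\dim_{\rm hyp}f_k\le2-\varepsilon$, having cycles of periods $s_k$ and rotation numbers $\alpha_k$. Moreover $\alpha_k$ has consecutive convergents $p'/q'$, $p/q$ such that $q$ and the next partial quotient tend to infinity with $k$. We pass to subsequences freely, take $k$ large, and often omit the index $k$.

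Translate so that $0$ belongs to the cycle, and let $v$ be the critical value of $f$. The critical values of $f^m$ are $v,\dots,f^{m-1}(v)$. Put $\beta=q\alpha-p$ and $\beta'=q'\alpha-p'$. Conjugating by $z\mapsto\bar z$ if necessary, assume $\beta'>0$. Then
$$0<\beta'<1/q,\qquad q\beta'-q'\beta=1,\qquad \theta_k:=\beta/\beta'<0,\qquad\theta_k\to0 .$$
Set
$$Q=sq,\qquad T=f^{sq'},\qquad F=f^{Q},$$
$$\Sigma=\{\operatorname{Im}u>2|\operatorname{Re}u|\},\qquad S=\{|\operatorname{Re}u|<5,\ \operatorname{Im}u>100\}.$$

**Proposition 2.1.** *For large $k$ there are an open set $U=U_k$, a height function ${\rm ht}:U\to(1,\infty)$, and holomorphic maps $\varphi_k:\Sigma\to U$ and $G_k:\{\operatorname{Im}u>0\}\to\mathbb C$ with the following properties.*

**(a)** *We have $G_k(u+1)=G_k(u)+1$ and $|G_k(u)-u|<1/100$, and $G_k(u)-u\to\theta_k$ as $\operatorname{Im}u\to\infty$. The map $\varphi_k$ is injective on sets of diameter less than $q/2$. Whenever the arguments lie in $\Sigma$,*
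$$T\varphi_k(u)=\varphi_k(u+1),\qquad F\varphi_k(u)=\varphi_k(G_ku).$$

**(b)** *The map $f$ is injective on $U$. If ${\rm ht}\,x>2$ and $0\le i\le Q$, then $f^i(x)\in U$ and $|{\rm ht}\,f^i(x)-{\rm ht}\,x|<1$. For an absolute constant $C_0$,*
$$4+\tfrac12\operatorname{Im}u\le{\rm ht}\,\varphi_k(u)\le C_0+2\operatorname{Im}u .$$

**(c)** *Suppose $u,u'\in S$, $0\le i<Q$ and $f^i\varphi_k(u)=\varphi_k(u')$. Then $G_k^a(u)-u'$ or $G_k^a(u')-u$ is an integer for some $0\le a\le12$.*

**(d)** *Along a subsequence, $G_k\to G$ locally uniformly, and $G\ne{\rm id}$.*

The rest of this section proves the proposition. Fix a large absolute integer $K$. Constants in $O(\cdot)$ are absolute and independent of $K$.

### 2.1. Polygons

Put $e(x)=T(x)-x$. Call $x$ *regular* if $e(x)\ne0$ and, on the closed disc $B_x=\overline B(x,K|e(x)|)$,
$$|T'-1|\le K^{-2},\qquad |F-{\rm id}|\le K^{-1}|e(x)|. \tag{1}$$
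Then $e=(1+O(1/K))e(x)$ on $B_x$. By Cauchy's estimate $F$ is univalent on $\frac12B_x$, and hence so is $f^i$ for $0\le i\le Q$. Since $f^i$ commutes with $T$, Koebe gives, for $|t|\le2$,
$$\begin{aligned}(f^i)'(x)\,e(x)&=(1+O(1/K))\,e(f^ix),\\ f^i(x+te(x))&=f^i(x)+(t+O(1/K))\,e(f^ix).\end{aligned}\tag{2}$$

Call $z$ *good* if the points $z_j=f^j(z)$, $0\le j<Q$, are all regular. Read the indices modulo $Q$, and put $e_j=e(z_j)$ and $j^+=j+sq'$. The oriented segments $[z_j,z_{j^+}]$ form $s$ closed $q$-gons, whose union we call $\Gamma(z)$.

The point $T(z_j)$ is either $z_{j^+}$ or $F(z_{j^+})$, so it lies in $B_{z_j}\cap B_{z_{j^+}}$. Therefore
$$e_{j^+}=(1+O(1/K))e_j,\qquad z_{j^+}-z_j=(1+O(1/K))e_j .$$
Call $\Gamma(z)$ *embedded* if its polygons are simple, positively oriented, and bound disjoint closed domains.

**Lemma 2.2.** *Let $z$ be good and $\Gamma(z)$ embedded. Every edge meeting $B(z_j,10|e_j|)$ lies on the polygon through $z_j$, within $12$ edges of $z_j$. In particular,*
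$$|z_l-z_j|\ge|e_j|/2\qquad(l\ne j).\tag{3}$$

*Proof.* Normalize $z_j=0$ and $e_j=1$. Every edge meeting $B(0,K)$ equals $1+O(1/K)$ as a vector. So from any edge meeting $B(0,10)$ we reach, within $12$ edges, a crossing of the segment $[-11i,11i]$.

All such crossings go from left to right. Along the segment, the winding number of $\Gamma(z)$ therefore jumps in the same direction at every crossing. It takes only the values $0$ and $1$. So the crossing at $0$ is the only one. ∎

Embeddedness is an open condition among good points. It is also closed, because by the lemma nonadjacent edges stay a definite distance apart relative to their lengths. Hence it persists along any path of good points.

### 2.2. Expanding the polygons

For large $k$, every $z\ne0$ sufficiently close to $0$ is good, since $\beta'\to0$ and $\theta_k\to0$. For the linear rotation, the edges advance the argument by $2\pi\beta'$ or $2\pi(\beta'-\beta)$, with total $2\pi(q\beta'-q'\beta)=2\pi$. Thus $\Gamma(z)$ is embedded for such $z$.

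The point $0$ is a source of the differential equation $\dot z=-i\,e(z)$. Take a nonconstant solution with $z(t)\to0$ as $t\to-\infty$. As long as $z(t)$ remains good, $\Gamma(z(t))$ remains embedded, and (2) gives
$$\dot z_j=-i(1+O(1/K))e_j .$$
Thus all edges move strictly outwards. The enclosed area $\mathcal A$ satisfies
$$\dot{\mathcal A}\ge\tfrac13\sum_j|e_j|^2\ge\frac{\mathcal A}{12Q}.$$

Regular points form a bounded set, because $\deg F>\deg T$. So $z(t)$ cannot stay good forever. Normalize time so that the supremum of the times up to which it is good is $0$. Since $|\dot e_j|\le|e_j|$, no $e_j$ vanishes at time $0$. Hence $z(0)$ is good, and
$$\text{equality is attained in (1) for some vertex }x=z_j(0).\tag{4}$$

For $0\le r<s$, define $\Pi_r$ on $\{\operatorname{Im}\zeta\ge0\}$ by
$$\Pi_r(m+iy)=z_{r+msq'}(-y)\qquad(m\in\mathbb Z,\ y\ge0),$$
interpolating linearly in $\operatorname{Re}\zeta$. Then
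$$d\Pi_r=e(\Pi_r)\,\bigl(d\zeta+O(1/K)|d\zeta|\bigr).\tag{5}$$
By (1), $\Pi_r$ is therefore affine up to relative error $O(1/K)$ on discs of radius $K/2$.

The polygons are simple and move strictly outwards, so they are strictly nested. Thus $\Pi_r$ induces a homeomorphism from $\{\operatorname{Im}\zeta\ge0\}/q\mathbb Z$ onto the closed domain bounded by the $r$-th polygon of $\Gamma(z(0))$, punctured at $f^r(0)$. These $s$ domains are disjoint.

Define ${\rm ht}\,\Pi_r(\zeta)=\operatorname{Im}\zeta$ and $U=\{{\rm ht}>1\}$. By (1), (2) and (5), for $\operatorname{Im}\zeta>1$ and $0\le i\le Q$,
$$f^i\Pi_r(\zeta)=\Pi_{r'}\bigl(\zeta+b+O(1/K)\bigr),\qquad r'+bsq'\equiv r+i\pmod Q.\tag{6}$$
The congruence determines $r'$, and determines the integer $b$ modulo $q$.

This gives the statement about heights of iterates in (b). It also shows that two points of $U$ with the same image under $f$ have coordinates within $O(1/K)$ of each other. They then lie in a disc on which $f$ is univalent. So $f$ is injective on $U$.

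### 2.3. The holomorphic chart

Give $\{\operatorname{Im}\zeta>1\}$ the complex structure pulled back by $\Pi=\Pi_0$. By (6), $T$ and $F$ lift to commuting injective holomorphic maps
$$\tilde T(\zeta)=\zeta+1+O(1/K),\qquad\tilde F(\zeta)=\zeta+O(1/K).$$
Moreover $\tilde T(iy)=1+iy$ exactly.

Glue the sides of the strip $0\le\operatorname{Re}\zeta\le1$ by $\tilde T$. By (5), the resulting Riemann surface is quasiconformally, hence conformally, a half-infinite cylinder. Lift its uniformization to a function $\Phi$ on the strip, and extend $\Phi$ by $\Phi\circ\tilde T=\Phi+1$.

The $\tilde T$-orbit of a point of the cone $\{\operatorname{Im}\zeta>K+|\operatorname{Re}\zeta|\}$ reaches the half-open strip exactly once. It does so within $2|\operatorname{Re}\zeta|+2$ forward or backward steps, staying above height $K/2$. So $\Phi$ is holomorphic and injective on this cone.

Let $\zeta$ lie in the smaller cone $\{\operatorname{Im}\zeta>3K+|\operatorname{Re}\zeta|\}$, and put $x=\Pi(\zeta)$. Then $\Phi\circ\Pi^{-1}$ is univalent on $B(x,K|e(x)|/10)$ and increases by $1$ from $x$ to $T(x)$. Koebe and (5) give
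$$d\Phi=d\zeta+O(1/K)|d\zeta|.$$
Normalize $\Phi(4Ki)=0$. Since the smaller cone is convex, $\Phi^{-1}$ is defined on the $20$-neighbourhood of $\Sigma$, and there
$$\Phi^{-1}(u)=4Ki+u+O(|u|/K).$$

Put $\varphi_k=\Pi\circ\Phi^{-1}$ and $G_k=\Phi\circ\tilde F\circ\Phi^{-1}$, extending $G_k$ by periodicity. This gives (a) and (b), except for the limit at $i\infty$.

For that limit, fix $k$ and use the coordinate $t=\log x/(2\pi i\beta')$ near $x=0$. In this coordinate $\tilde T$ is $t+1+o(1)$ and $\tilde F$ is $t+\theta_k+o(1)$. The function $\Phi$ is univalent on $t$-discs about $t(\Pi(iy))$ whose radii tend to infinity with $y$. By Koebe it is asymptotically affine there, and $\Phi\circ\tilde T=\Phi+1$ forces its slope to tend to $1$. So the bounded periodic function $G_k-{\rm id}$ has limit $\theta_k$.

We now prove (c). By (6), $s$ divides $i$, and $\Phi^{-1}(u')-\Phi^{-1}(u)=b+O(1/K)$ for an integer $b$ with $bsq'\equiv i\pmod Q$. Since $u,u'\in S$, we have $|b|\le11$.

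- If $b\ge0$, then $bsq'=i+aQ$ with $0\le a\le b$. Hence $\varphi_k(u+b)=\varphi_k(G_k^au')$.
- If $b<0$, then $i+|b|sq'=aQ$ with $0<a\le12$. Hence $\varphi_k(u'+|b|)=\varphi_k(G_k^au)$.

The injectivity in (a) gives (c).

### 2.4. The limit is not the identity

The maps $G_k$ form a normal family. Suppose $G_k\to{\rm id}$ along a subsequence. We contradict (4).

Let $z_j,e_j$ now denote their values at time $0$, and put
$$F_{[j]}(x)=\frac{F(z_j+xe_j)-z_j}{e_j}.$$

**Step 1: $F_{[j]}\to{\rm id}$ on $B(0,1)$, uniformly in $j$.**

Rescale $F$ in the same way at the points $z(-y)$, for $y=4K+1,4K,\dots,0$. By (1) these rescalings form normal families on $B(0,K)$. The first converges to the identity on an open set, since $G_k\to{\rm id}$. Vitali's theorem propagates the convergence along this chain of overlapping discs to $F_{[0]}$. The univalent conjugacies $f^j$ in (2) transfer it to every $j$.

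**Step 2: along a subsequence there are indices $j=j(k)$ such that $F_{[j]}\to{\rm id}$ locally uniformly on $\mathbb C$.**

Otherwise there are $R_0,c_0>0$ such that $\sup_{B(0,R_0)}|F_{[j]}-{\rm id}|\ge c_0$ for all large $k$ and all $j$.

Take any indices $j(k)$. Pass to a subsequence along which the sets of critical values of $F_{[j]}$ converge, in the Hausdorff metric of the sphere, to a set $X$. Consider the points having a neighbourhood on which $F_{[j]}\to{\rm id}$ uniformly, and let $V$ be the component of this set containing $0$. The domain $V$ contains $B(0,1)$ but not $\overline B(0,R_0)$. It is simply connected, by the maximum principle. Hence $\partial V\cap\overline B(0,R_0+1)$ contains a continuum of diameter at least $1$.

We claim that $\partial V\cap\mathbb C\subset X$. If not, some disc $D$ about a point of $\partial V$ contains no critical value of $F_{[j]}$ for large $k$. On a small disc in $D\cap V$ there are inverse branches converging to the identity. They extend univalently to $D$, and by Koebe and Vitali they converge to the identity there. This gives $D\subset V$, a contradiction.

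Let $\mathcal C$ be the set of critical values of $F$, so $|\mathcal C|\le Q$. The indices $j(k)$ were arbitrary. Therefore, given $\delta\in(0,1/10)$, for all large $k$ and **every** $j$, the disc $\overline B(z_j,(R_0+1)|e_j|)$ contains a continuum of diameter at least $|e_j|$ lying within $\delta|e_j|$ of $\mathcal C$. We show that $\mathcal C$ has too few points for this.

Choose increasing maximal $2^{-m}$-separated subsets of $\mathcal C$, starting at a scale larger than all the $|e_j|$. Give a point weight $2^{-m}$ if it first appears at stage $m$. For $t\le\max|e_j|$, the points of weight at least $t$ are $t$-separated and $2t$-dense in $\mathcal C$.

Count the pairs $(j,x)$ with $x\in\mathcal C\cap B(z_j,(R_0+2)|e_j|)$ and with the weight of $x$ in $[\delta|e_j|,|e_j|]$. Below, $C$ depends only on $R_0$.

- Fix $j$. Covering the continuum requires at least $1/(6\delta)$ points of weight at least $\delta|e_j|$. At most $C$ of them have weight greater than $|e_j|$.
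- Fix $x$. By (3), each dyadic range of $|e_j|$ contributes at most $C$ indices $j$. So there are at most $C\log(1/\delta)$ indices in total.

Thus
$$Q\Bigl(\frac1{6\delta}-C\Bigr)\le CQ\log\frac1\delta ,$$
which is false for small $\delta$. This proves Step 2.

**Step 3: the contradiction.**

For the indices $j$ of Step 2, $F_{[j]}$ is univalent on discs whose radii tend to infinity. So is every $f^i$ with $0\le i<Q$, in the same coordinate. By Koebe these maps are asymptotically affine, uniformly in $i$.

The map $f^i$ sends $z_j$ to $z_l$ or to $F(z_l)=z_l+o(e_l)$, where $l=j+i$, and it commutes with $T$. In the rescaled coordinates at $z_j$ and $z_l$, it therefore converges to the identity. Consequently, along a subsequence and uniformly in $l$, we have $F_{[l]}\to{\rm id}$ on compact sets, and the rescalings of $T$ at $z_l$ converge to one affine map $x\mapsto\mu x+1$.

The ratio of consecutive edges is then $\mu+o(1)$. Around a simple positively oriented polygon, the principal logarithms of these ratios sum to $2\pi i$. Since $q\to\infty$, we get $\mu=1$. Both inequalities in (1) are therefore strict at every vertex for large $k$, contradicting (4). Proposition 2.1 is proved. ∎

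## 3. The parabolic limit

### 3.1. Two classical facts

Through $Z=e^{2\pi iu}$, the maps $G_k$ and $G$ define germs $g_k\to g$ fixing $0$, with
$$g_k'(0)=e^{2\pi i\theta_k},\qquad g(Z)=Z+c_1Z^{\nu+1}+\cdots,\quad c_1\ne0 .$$
Put $\mathcal L=\{\operatorname{Re}w<0\}$ and $\mathcal R=\{\operatorname{Re}w>0\}$. For the following facts see [Mi, §10], [S1, §4 and Appendix], [S2] and [D].

**Fatou coordinates.** The germ $g$ has $\nu$ attracting and $\nu$ repelling directions, which alternate. Choose any repelling direction and lift it to $0\le\operatorname{Re}u<1$. For some $R>0$, writing $\mathcal H_\pm=\{\pm\operatorname{Im}w>R\}$, there are holomorphic maps
$$\psi:\mathcal L\cup\mathcal H_+\cup\mathcal H_-\to S,\qquad\psi_\pm:\mathcal R\cup\mathcal H_\pm\to S .$$
They are univalent on each of these half-planes and conjugate $w\mapsto w+1$ to $G$. The set $\psi(\mathcal L)$ is the repelling petal. The sets $\psi_\pm(\mathcal R)$ are the two adjacent attracting petals, which are disjoint in the $u$-plane even if $\nu=1$.

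For $\pm\operatorname{Im}w$ large, the inverse horn maps
$$E_\pm=\psi^{-1}\circ\psi_\pm$$
are defined and commute with integer translations. The differences $E_\pm(w)-w$ have limits at $\pm i\infty$.

We parametrize attracting petals compatibly with integer translation in $u$. Their quotients by $G$ give $\nu$ *attracting cylinders* $\mathbb C/\mathbb Z$. If $\nu=1$, then $\psi_--\psi_+=\pm1$ on $\mathcal R$, and
$$\psi(w)=\frac i{2\pi}\log(-w)+{\rm const}+o(1)\qquad(w\to\infty\text{ in }\mathcal L).\tag{7}$$

**Lavaurs' theorem.** Suppose $\nu=1$. After passing to a subsequence, there are $\tau\in\mathbb C$ and integers $N_k\to\infty$ with the following property. For every domain $D\Subset\mathcal L$ and integer $M$ with $D-\tau+M\Subset\mathcal R$, there are holomorphic maps $\lambda_k(w)\to w-\tau+M$ on $D$ such that
$$G_k^{N_k-M}\bigl(\psi_\pm(\lambda_k(w))\bigr)\equiv\psi(w)\pmod{\mathbb Z}.\tag{8}$$
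The intermediate orbit stays in $\{\operatorname{Im}u>100\}$. Also, for one of the two signs,
$$E_\pm(w-\tau)-w\ \text{ tends to a real number at }\pm i\infty.\tag{9}$$
Indeed, at the end corresponding to $Z=0$ the return map of $g_k$ has multiplier $e^{\pm2\pi i/\theta_k}$, and $\theta_k$ is real.

### 3.2. The critical orbit

Call a point $u$ of one of the attracting petals above a *critical limit* if, along a subsequence,
$$\varphi_k(u_k)=f_k^{m_k}(v_k),\qquad u_k\to u,\qquad m_k/Q_k\text{ bounded}.\tag{10}$$
If a critical limit exists, fix one and pass to its subsequence.

**Lemma 3.1.** *All critical limits project to a single point $v_*$ of a single attracting cylinder.*

*Proof.* Compare the fixed critical limit with another one, along a common subsequence. Label them $u,u'$ so that $m'_k-m_k=NQ+i$, with $N\ge0$ constant and $0\le i<Q$. Then $f^i\varphi_k(G_k^Nu_k)=\varphi_k(u'_k)$. Apply Proposition 2.1(c) and pass to the limit. The $G$-orbits of $u$ and $u'$ meet modulo $\mathbb Z$. ∎

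Let $\mathcal V_\pm\subset\mathbb C$ be the $\mathbb Z$-orbit representing $v_*$ if $v_*$ exists and lies in the cylinder of $\psi_\pm$. Otherwise let $\mathcal V_\pm$ be empty. For every compact $D\subset\mathcal R\setminus\mathcal V_\pm$ and every $N$,
$$\varphi_k\psi_\pm(D)\text{ contains no critical value of }F^N\text{ for large }k.\tag{11}$$

### 3.3. Pulling back into the repelling petal

Put $\chi_k=\varphi_k\circ\psi$ on $\mathcal L$. It is univalent on any given compact subset for large $k$.

**Lemma 3.2.** *Let $X$ be a noncompact simply connected Riemann surface, let $x_0\in X$, and let $\eta_k:X\to\mathbb C$ be holomorphic. Assume:*

1. *Every point has a neighbourhood on which $\eta_k$ is injective for all large $k$.*
2. *For every $X'\Subset X$ and every $N$, the set $\eta_k(X')$ contains no critical value of $F^N$ for large $k$.*
3. *Near $x_0$ we have $\eta_k=\varphi_k\circ\sigma_k$ with $\sigma_k\to\psi\circ E$, where $E$ is a univalent germ with $E(x_0)\in\mathcal L\cup\mathcal H_+\cup\mathcal H_-$.*

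*Then $E$ extends to a locally univalent function on $X$. For every domain $X'\Subset X$ containing $x_0$ and every large $N$, there are holomorphic maps $E_k\to E$ on $X'$ with*
$$F^N\circ\chi_k\circ(E_k-N)=\eta_k.\tag{12}$$
*Near $x_0$, the map $\chi_k\circ(E_k-N)$ equals $\varphi_kG_k^{-N}\sigma_k$. If the $\eta_k$ are eventually injective on every compact set, then $E$ is injective.*

*Proof.* Choose a simply connected domain $X''$ with $X'\Subset X''\Subset X$. Fix $N$. For large $k$, assumption 2 shows that the germ $\varphi_kG_k^{-N}\sigma_k$ extends to a lift $\eta_{k,N}$ on $X''$ with $F^N\eta_{k,N}=\eta_k$.

For large $N$, the disc $D_N=B(E(x_0)-N,N/2)$ is relatively compact in $\mathcal L$. As $k\to\infty$, we have $\chi_k^{-1}\eta_{k,N}\to E-N$ near $x_0$.

The lifts are injective on the neighbourhoods in assumption 1. Applying Koebe along a fixed finite system of such neighbourhoods gives, for large $k$,
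$$\operatorname{diam}\eta_{k,N}(X')\le C\,|\chi_k'(E(x_0)-N)|,$$
with $C$ independent of $N$. If $N>10C$, the one-quarter theorem gives $\eta_{k,N}(X')\subset\chi_k(D_N)$.

The maps $E_k=\chi_k^{-1}\eta_{k,N}+N$ are therefore defined and bounded on $X'$. By Vitali's theorem they converge to an extension of $E$. The injectivity statements follow from Hurwitz's theorem. ∎

By (11), the lemma applies to $\varphi_k\psi_\pm$ on the universal cover of $\mathcal R\setminus\mathcal V_\pm$. Every path can be moved into $\mathcal R$ by an integer translation. Hence **$E_\pm$ continues analytically along every path in $\mathbb C\setminus\mathcal V_\pm$.** Translating a path by an integer translates the resulting value by the same integer.

**Lemma 3.3.** *Suppose two continuations of the maps $E_+,E_-$ take the same value at points $w_1$ and $w_2$. Then they come from the same sign, and $w_1=w_2$. The same holds with values and points taken modulo $\mathbb Z$.*

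*Proof.* Translate both paths into $\mathcal R$ by the same integer. Call the signs $\epsilon_1,\epsilon_2$ and the common value $x$. Apply (12) to both paths with the same $N$. By Hurwitz's theorem there are $w_{i,k}\to w_i$ with
$$\varphi_k\psi_{\epsilon_i}(w_{i,k})=F^N\chi_k(x-N)\qquad(i=1,2).$$
The injectivity of $\varphi_k$ gives $\psi_{\epsilon_1}(w_1)=\psi_{\epsilon_2}(w_2)$. The two petals are disjoint and univalently parametrized, so the first claim follows. The second follows by translating one path. ∎

Let $W_\pm\subset\mathbb C/\mathbb Z$ be the set of values of all continuations of $E_\pm$. These sets are open, connected and disjoint, and $W_\pm$ contains a punctured neighbourhood of $\pm i\infty$.

**Lemma 3.4.** *The continuation of $E_+$ is not single-valued on $\mathbb C\setminus\mathcal V_+$. Consequently a critical limit exists, and $\nu=1$.*

*Proof.* A single-valued continuation would be injective by Lemma 3.3. Since $\mathcal V_+$ is discrete, it would be a Möbius map. Commuting with $w+1$, it would be a translation. Then $W_+$ would be dense and would meet $W_-$, which is impossible.

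In particular $\mathcal V_+\neq\emptyset$. The repelling direction was arbitrary, so every attracting cylinder contains $v_*$. By Lemma 3.1 there is only one such cylinder. ∎

From now on $\mathcal V=\mathcal V_+=\mathcal V_-$, and we use the subsequence and the number $\tau$ from Lavaurs' theorem.

## 4. Two limits of inverse branches

### 4.1. The lattice

Assume that (9) holds with the sign $+$. In the other case, exchange the two ends in the next lemma. Put $h_\pm(w)=E_\pm(w-\tau)$ and $w_*=v_*+\tau\in\mathbb C/\mathbb Z$.

**Lemma 4.1.** *There is a simple polygonal arc $\gamma\subset\mathbb C/\mathbb Z$ from $w_*$ to $+i\infty$, with finitely many vertices, for which the following holds. Let $\Omega\subset\mathbb C$ be the preimage of its complement. Then $h_-$ extends to a univalent map $h:\Omega\to\Omega$ commuting with integer translations. For some $\omega\notin\mathbb R$, the maps $h^m-m\omega$ converge locally uniformly on $\Omega$ to a univalent function.*

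*Proof.* Work on the sphere $\mathbb C/\mathbb Z\cup\{\pm i\infty\}$. Let $O$ be the component of the complement of the continuum $\overline{W_-}$ that contains $W_+\cup\{+i\infty\}$. It is simply connected and hyperbolic, and it omits $-i\infty$.

We claim that $w_*\in O$. Otherwise $h_+$ continues to a holomorphic map
$$O\to W_+\cup\{+i\infty\}\subset O .$$
By (9), it fixes $+i\infty$ with multiplier of modulus one. By the Schwarz lemma it is an automorphism of $O$. Now continue $h_+$ along a path to a point $x\in W_-\setminus\{w_*\}$. The value lies in $W_+\subset O$, so it also equals $h_+(x')$ for some $x'\in O$. Lemma 3.3 gives $x=x'$, which is absurd.

Choose $\gamma$ in $O$. Its complement in the sphere is a simply connected hyperbolic domain containing $\overline{W_-}$. By Lemma 3.3, $h_-$ continues univalently to this domain. Its image lies in the relatively compact subset $W_-\cup\{-i\infty\}$. So the fixed point $-i\infty$ is attracting and attracts every orbit.

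Near that end,
$$h(w)=w+\omega+O(e^{-2\pi|\operatorname{Im}w|}),\qquad\operatorname{Im}\omega<0 .$$
The errors are summable along orbits, so $h^m-m\omega$ converges. The limit commutes with $w+1$. It is therefore nonconstant, and hence univalent. ∎

### 4.2. The return

**Lemma 4.2.** *There are a cone $\Sigma_1=\Sigma+iy_0$, an integer $N_1$, and a univalent map*
$$\rho:\Sigma_1\to\{|\operatorname{Im}w|\le R\}$$
*with the following property. On any domain $X'\Subset\Sigma_1$, for every large $N$, there are holomorphic maps $\rho_k\to\rho$ with*
$$F^{N+N_1}\circ\chi_k\circ(\rho_k-N)=\varphi_k.\tag{13}$$

*Proof.* By Lemma 3.4 there is a loop in $\mathcal R\setminus\mathcal V$, based at a point $w_0$ of large imaginary part, along which $E_+$ continues to a different germ. Apply Lemma 3.2 to this loop. For a large fixed $N_0$ and all large $k$, the lift $\varphi_kG_k^{-N_0}\psi_+$ of $\varphi_k\psi_+$ through $F^{N_0}$ continues to a different lift. We also take $N_0$ so large that $m_k\le N_0Q$ in (10).

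Proposition 2.1(a,b) gives two facts about the critical orbit.

**(A)** For each $N$ and all large $k$, we have $f^i(v)\in U$ for $N_0Q\le i\le NQ$. This holds because the $G$-orbit of the critical limit stays in its petal.

**(B)** There is $Y>2$ such that, for large $k$, no point $f^i(v)$ with $i\le N_0Q$ lies in $\{{\rm ht}>Y\}$. Indeed, the point $f^{m_k+N_0Q}(v)=\varphi_k(G_k^{N_0}u_k)$ has bounded height, and heights greater than $2$ change by less than $1$ in $Q$ steps.

Choose $y_0$ so large that $G_k^{-j}u\in\Sigma$ and ${\rm ht}\,\varphi_k(G_k^{-j}u)>Y+1$ for all $u\in\Sigma_1$ and $0\le j\le N_0$. Call $\varphi_k(G_k^{-N_0}u)$ the *principal* $F^{N_0}$-preimage of $\varphi_k(u)$.

Let $x$ be any other $F^{N_0}$-preimage of $\varphi_k(u)$, with $u\in\Sigma_1$. Let $a<N_0Q$ be the last time at which its $f$-orbit differs from that of the principal preimage. Since $f$ is injective on $U$,
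$$f^a(x)\notin U,\qquad{\rm ht}\,f^{a+1}(x)>Y.\tag{14}$$
It follows that, for each $N$ and all large $k$,
$$\text{no such }x\text{ is a critical value of }F^N.\tag{15}$$
For if $x=f^i(v)$ with $i<NQ$, then (B) and (14) give $i+a\ge N_0Q$. Then (A) contradicts (14).

Extend the loop by a vertical segment from $w_0$ to a point $w_1$ with $u_1=\psi_+(w_1)\in\Sigma_1$. Distinct lifts remain distinct along the segment. Apply Lemma 3.2 to the extended path, with some $N_1\ge N_0$. We obtain germs $\eta_k$ at $u_1$ such that:

- $F^{N_1}\eta_k=\varphi_k$;
- $\chi_k^{-1}\eta_k$ converges to a univalent germ with values in $\mathcal L$;
- the lift $F^{N_1-N_0}\eta_k$ is not principal.

By (B), this last lift extends to all of $\Sigma_1$. By uniqueness of lifts, it is nowhere principal. By (15), $\eta_k$ also extends to $\Sigma_1$ and satisfies assumption 2 of Lemma 3.2. It is injective wherever $\varphi_k$ is. Lemma 3.2 now gives a univalent $\rho$ satisfying (13), with $F^N\chi_k(\rho_k-N)=\eta_k$.

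Finally, suppose $\rho(u)\in\mathcal H_\pm$ for some $u$. The entire $G$-orbit of $\psi(\rho(u)-N)$ then lies in $S$. For large $k$, the $f$-orbit of $\chi_k(\rho_k(u)-N)$ therefore stays in $U$ for $(N+N_1)Q$ steps. This contradicts (14). ∎

## 5. Proof of Theorem A

### 5.1. Realizing the limits by inverse branches

Let $D\subset\mathcal L$ be a domain. Call a holomorphic map $H:D\to\mathcal L$ *realized* if, on every domain $D'\Subset D$, there are holomorphic maps $H_k\to H$ and integers $n_k$ with
$$f_k^{n_k}\circ\chi_k\circ H_k=\chi_k,\qquad n_k/Q_k\to\infty .$$

Compositions of realized maps are realized. If $H$ is realized, $j\in\mathbb Z$, and $H+j$ has values in $\mathcal L$, then $H+j$ is realized. To see this, replace $H_k$ by $\psi^{-1}G_k^j\psi H_k$ and $n_k$ by $n_k-jQ$.

Long $G_k$-orbits modulo $\mathbb Z$ come from orbits of $f$, in the following sense. Suppose $u,u'\in S$ and $u'=G_k^N(u)+B$, with $N\ge100$, $B\in\mathbb Z$, and the intermediate orbit in $\{\operatorname{Im}u>100\}$. Let $B_j$ be a nearest integer to
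$$\operatorname{Re}\bigl((1-j/N)u+(j/N)u'-G_k^ju\bigr).$$
Then $B_0=0$, $B_N=B$, $|B_{j+1}-B_j|\le1$, and $|\operatorname{Re}(G_k^ju+B_j)|<6$. At these points Proposition 2.1(a) gives
$$f^{Q+bsq'}\varphi_k(x)=\varphi_k(G_kx+b)\qquad(b=-1,0,1).$$
For $b=-1$, write $\varphi_k(x)=T\varphi_k(x-1)$. Composing these identities gives
$$f^{NQ+Bsq'}\varphi_k(u)=\varphi_k(u').$$
The exponent is at least $NQ/2$, since $|B|\le10+N/100$.

Apply this to the orbits in (8), and then apply (12). On every domain $D\Subset\Omega\cap\mathcal L$, an integer translate of $h$ is realized. By composition and translation, $h^m-j$ is realized on $D$ whenever $m\ge1$, $j\in\mathbb Z$, and its values lie in $\mathcal L$. By (13), every map
$$\rho\circ\psi\circ(h^m-j)-j'\qquad(j'\in\mathbb Z)\tag{16}$$
is then realized on $D$, provided that it is defined there and has values in $\mathcal L$.

### 5.2. An iterated function system

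In this subsection $c,C$ are positive constants independent of the large integer $n$.

Choose $j_0\in\mathbb Z$ with $\operatorname{Re}\omega-j_0\le-1$. Put
$$\kappa=\tfrac14\min(1,|\operatorname{Im}\omega|),\qquad\Delta_n=B\bigl(n(\omega-j_0),\kappa n\bigr).$$
Then $2\Delta_n\subset\mathcal L$, and every lattice point $m\omega-j$ in $2\Delta_n$ has $m\ge1$.

By (7), on $2\Delta_n$ we have
$$|\psi'|\asymp\frac1n,\qquad\operatorname{Im}\psi=\frac{\log n}{2\pi}+O(1),\qquad|\operatorname{Re}\psi|<5 .$$
Thus $\psi(2\Delta_n)\subset\Sigma_1$ for large $n$.

Koebe on the cone $\Sigma_1$ gives $|\rho'(u)|\ge(\operatorname{Im}u)^{-C}$ at these points. Also $|\rho'(u)|\le C$, since the image of $\rho$ lies in a strip. So $\Theta=\rho\circ\psi$ is univalent on $2\Delta_n$, and for some number $r_n$,
$$|\Theta'|\asymp\frac{r_n}n\ \text{ on }\Delta_n,\qquad(\log n)^{-C}\le r_n\le C.\tag{17}$$

The set $\Theta(\Delta_n)$ contains a disc of radius $cr_n$ and lies in the strip $\{|\operatorname{Im}w|\le R\}$. Near this strip, $\mathbb C\setminus\Omega$ is a periodic union of segments, finitely many in each period. Hence there is a disc $D_n$, of radius comparable to $r_n$, with
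$$2D_n\subset\Theta(\Delta_n)\cap\Omega .$$
Subtracting the same integer from $\Theta$ and $D_n$, we may assume $D_n\subset\{-C<\operatorname{Re}w<-1\}$. By (17), the set $\Theta^{-1}(\frac12D_n)$ contains a disc $\Delta_n'\subset\Delta_n$ of radius $cn$.

Since $\gamma$ is polygonal, the hyperbolic distance in $\Omega$ from a fixed base point to any point of $D_n$ is $O(1+|\log r_n|)=O(\log\log n)$. The univalent maps $h^m-m\omega$ converge to a univalent map. Koebe therefore gives $\Lambda=(\log n)^C$ such that
$$|h^m(w)-m\omega|\le\Lambda,\qquad|(h^m)'(w)|\ge\Lambda^{-1}\qquad(m\ge1,\ w\in D_n).\tag{18}$$

Since $\omega\notin\mathbb R$, the disc $\frac12\Delta_n'$ contains at least $cn^2/\Lambda^2$ lattice points $m\omega-j$ with mutual distances at least $3\Lambda$. For each of them consider
$$H_{m,j}=\Theta\circ(h^m-j):D_n\to\tfrac12D_n .$$
These maps are univalent and have disjoint images, by (18). They are of the form (16), so they are realized. By (17) and (18),
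$$\#\{H_{m,j}\}\ge\frac{n^2}{(\log n)^C},\qquad|H_{m,j}'|\ge\frac1{n(\log n)^C}.$$

Fix $n$ and take $k$ large. The approximating maps send $\frac34D_n$ univalently to disjoint subsets of $\frac23D_n$, with the same derivative bound up to a factor $2$. Through the conformal chart $\chi_k$, they are inverse branches of positive iterates of $f_k$.

We use the following standard fact [S1, Lemmas 2.1 and 2.2]. The limit set of such a finite system is contained in a compact expanding invariant set. If the system has $M$ maps, with derivatives at least $\sigma$ in modulus, then its limit set has dimension at least $\log M/\log(1/\sigma)$. Therefore
$$\liminf_{k\to\infty}\dim_{\rm hyp}f_k\ \ge\ \frac{2\log n-C\log\log n}{\log n+C\log\log n}.$$

The right side tends to $2$ as $n\to\infty$. This contradicts $\dim_{\rm hyp}f_k\le2-\varepsilon$. Theorem A is proved, and with it Theorem B and Corollary C. ∎
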